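# The weight part of Serre's conjecture over imaginary quadratic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Serre weights of the two-dimensional mod $p$ Galois representations arising in the cohomology of Bianchi groups, for $p\ge 7$ and under the Taylor–Wiles hypothesis. The prime $p$ may split, remain inert or ramify, the local representations are arbitrary, and no lift to characteristic zero is required.

## 1. Introduction

### 1.1. The weights of Bianchi eigenclasses

Let $F$ be an imaginary quadratic field. The locally symmetric spaces $X_K$ of $\mathrm{GL}_2/F$ are hyperbolic $3$-manifolds, and their mod $p$ cohomology contains many Hecke eigenclasses which do not lift to characteristic zero. Scholze [Sch] attached to every eigenclass a semisimple representation $\bar r:G_F\to \mathrm{GL}_2(\overline{\mathbf F}_p)$. We call these representations *automorphic*.

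A *Serre weight* is an irreducible $\overline{\mathbf F}_p$-representation $\sigma=\otimes_{v|p}\sigma_v$ of $\mathrm{GL}_2(\mathcal O_F/p)$. Let $W(\bar r)$ be the set of $\sigma$ such that $\bar r$ occurs in $H^*(X_K,\sigma^\vee)$ for some level $K$ prime to $p$. The weight part of Serre's conjecture predicts $W(\bar r)$ in terms of sets $W(\bar r|_{G_{F_v}})$, defined by the existence of crystalline lifts. By [GLS], these sets agree with the explicit recipe of Buzzard–Diamond–Jarvis [BDJ] and its extension to ramified fields. We prove the following.

**Theorem 1.1.1.** *Let $p\ge7$, and let $\bar r:G_F\to\mathrm{GL}_2(\overline{\mathbf F}_p)$ be automorphic, with $\bar r|_{G_{F(\zeta_p)}}$ irreducible. Then*
$$W(\bar r)=\{\otimes_{v|p}\sigma_v:\ \sigma_v\in W(\bar r|_{G_{F_v}})\}.$$

In particular, $\bar r$ occurs with trivial coefficients at level prime to $p$ if and only if each $\bar r|_{G_{F_v}}$ has a crystalline lift with Hodge–Tate weights $\{0,1\}$. The theorem also gives the existence of companion forms when $\bar r|_{G_{F_v}}$ is a sum of two characters.

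Over totally real fields the corresponding result is due to Gee–Kisin and Gee–Liu–Savitt [GK, GLS], and its proof uses lifts to characteristic zero. Over imaginary quadratic fields the question was posed, and tested numerically, by Torrey [Tor].

The closest earlier theorem is that of Le–Le Hung [LLH], for $\mathrm{GL}_n$ over CM fields of larger degree. They assume that $\bar r$ is tame and sufficiently generic at $p$, and that it has an automorphic lift to characteristic zero. They rely on local-global compatibility for torsion classes [CN, Hev], which needs several $p$-adic places and does not apply to quadratic fields.

### 1.2. The method

Patching in the manner of Calegari–Geraghty [CG] attaches to each $\sigma$ a module in characteristic $p$, which is nonzero exactly when $\sigma\in W(\bar r)$. We compute its support cycle in three steps.

First we prove local-global compatibility at $p$ over a cyclic extension $F'/F$ of degree $p$ in which the $p$-adic places split. This is a version of the degree-shifting argument of [ACC+, CN, Hev]. Our version does not need $p$ to split in $F$.

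Next we descend to $F$. Smith theory, as used by Treumann–Venkatesh [TV], compares cohomology over $F$ and $F'$, but only modulo $p$. The new point is that a Herbrand quotient retains enough information from characteristic zero. It shows that the patched cycle over $F$ is a linear combination of special fibres of irreducible components of potentially crystalline deformation rings.

The last step is local. We use the stacks of Caraiani–Emerton–Gee–Savitt [CEGS] to show that these constraints determine the cycles up to a common scalar. Passing between types through their special fibres is an idea which goes back to Taylor's Ihara avoidance, and it was used at $p$ in [CN, LLH]. We show that it reaches every branch of the Galois moduli stack, for every $p$-adic field and every residual representation. The proof places the Breuil–Kisin models of all tame types in one convex subset of a product of trees. Trees were used to study individual Kisin varieties in [PR, Hel].

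### 1.3. An outline of the paper

Section 2 proves the local theorem, and Section 3 fixes the global data. Section 4 proves local-global compatibility over $F'$. Section 5 carries out the descent, and Section 6 proves Theorem 1.1.1, with a separate argument for Steinberg weights.

### 1.4. Final comments

We do not optimise the level away from $p$, and we do not prove that any representation is automorphic. We use that $F$ is quadratic chiefly through the concentration of non-Eisenstein cohomology in two degrees.

Section 4 uses the endoscopic classification for quasi-split unitary groups [Mok], whose remaining inputs are supplied by [AGIKMS] and [HD].

### 1.5. Notation and conventions

**Coefficients.** We write $\mathcal O$ for the ring of integers of a sufficiently large finite extension of $\mathbf Q_p$, with uniformiser $\varpi$ and residue field $\mathbf F$. The cycle of a module $M$ in dimension $D$ is $[M]_D$.

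**Galois representations.** Our normalisations are those of [CEGS]. Frobenius elements are geometric, and the cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$. The Hecke polynomial at a good place $w$ is $X^2-T_wX+q_wZ_w$. We put $\mathrm{rec}^T(\pi)=\mathrm{rec}(\pi\otimes|\det|^{-1/2})$.

**Weights.** Let $K/\mathbf Q_p$ be finite. A representation of $G_K$ has *weight* $\lambda=(\lambda_{\iota,1}\ge\lambda_{\iota,2})_\iota$ if its $\iota$-labelled Hodge–Tate weights are $\lambda_{\iota,1}+1,\lambda_{\iota,2}$.

Let $\sigma=\otimes_j\det^{t_j}\mathrm{Sym}^{s_j}$ be a Serre weight for $K$, and lift each embedding $j$ of the residue field to an embedding of $K$. Put
$$V_\sigma=\big(\otimes_j{\det}^{t_j}\,\mathrm{Sym}^{s_j}\mathcal O^2\big)^\vee .$$
This is a lattice in an algebraic representation, of highest weight $\lambda_\sigma$ say, and $V_\sigma/\varpi=\sigma^\vee$. We call $\sigma$ *Steinberg* if all $s_j=p-1$.

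**Deformation rings.** For $\bar\rho:G_K\to\mathrm{GL}_2(\mathbf F)$ let $R$ be the framed deformation ring. Let $R^\sigma$ be its crystalline quotient of weight $\lambda_\sigma$, and $R^\tau$ its potentially crystalline quotient of weight $0$ and tame inertial type $\tau$. These are reduced, $\mathcal O$-flat, and zero or equidimensional of dimension $5+[K:\mathbf Q_p]$. By definition $W(\bar\rho)=\{\sigma:R^\sigma\neq0\}$.

We write $\sigma(\tau)$ for the representation of $\mathrm{GL}_2(\mathcal O_K)$ attached to $\tau$. Its reduction is multiplicity free, with set of constituents $\mathrm{JH}(\tau)$.

## 2. Linking the branches of the Galois moduli stack

In this section $p>2$, the field $K/\mathbf Q_p$ has ramification index $e$ and residue degree $f$, and $\bar\rho$ is not très ramifiée.

### 2.1. Statement of the result

Let $\mathcal C^\tau$ be the special fibre of the stack of rank two Breuil–Kisin modules of height at most one and type $\tau$ which satisfy the determinant condition. Let $\mathcal Z^\tau$ be its image in the stack of étale $\varphi$-modules. We use the following results.

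- **(C1)** There is a normal, $\mathcal O$-flat scheme $Y^\tau$, projective over $R^\tau$, with $Y^\tau[1/p]=\operatorname{Spec}R^\tau[1/p]$. Its special fibre is the pull-back of $\mathcal C^\tau$ [CEGS, §3.10].
- **(C2)** The ring $R^\tau/\varpi$ is generically reduced [CEGS, Prop. 5.1.1].
- **(C3)** If $\tau$ is not scalar, then $\mathcal C^\tau$ has $2^f$ irreducible components. Exactly $\#\mathrm{JH}(\tau)$ of them map generically isomorphically onto components of $\mathcal Z^\tau$, and the others are contracted [CEGS, §§4.6–4.9].
- **(C4)** For non-Steinberg $\sigma$, let $B_\sigma$ be the set of minimal primes of $R^\sigma/\varpi$, viewed in $\operatorname{Spec}R$. The $B_\sigma$ are disjoint, and the set of minimal primes of $R^\tau/\varpi$ is $\bigsqcup_{\sigma\in\mathrm{JH}(\tau)}B_\sigma$.

Statement (C4) is [CEGS2, Thm. 1.2], read on the versal rings of the Emerton–Gee stack. We call the elements of $B=\bigsqcup B_\sigma$ *branches*.

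**Theorem 2.1.1.** *Let $m:B\to\mathbf Q$ be constant on the branches of each irreducible component of each $\operatorname{Spec}R^\tau$. Then $m$ is constant.*

We fix such a function $m$ for the rest of this section.

### 2.2. Breuil–Kisin modules and trees

Let $M=\oplus_{i\in\mathbf Z/f}M_i$ be a rank two étale $\varphi$-module with coefficients in an algebraically closed field $\kappa\supset\mathbf F$. Each $M_i$ is a plane over $\kappa((v))$. Let $\mathcal T_i$ be its Bruhat–Tits tree, with edges of length $1$. The points of $\mathcal T_i$ are the additive norms on $M_i$ up to constants.

Frobenius induces maps $\Phi:\mathcal T_{i-1}\to\mathcal T_i$. They multiply distances by $p$, take vertices to vertices, and are bijective on the directions at each vertex. Put
$$\Omega=\Big\{x\in\prod_i\mathcal T_i:\ d(x_i,\Phi x_{i-1})\le e\ \text{ for all } i\Big\}.$$
This set is convex, because distance in a tree is convex along geodesics.

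A lattice with tame descent data in $M$ is the unit ball of a tuple of norms $\nu_i$. Its type is given by the values of $\nu_i$ on a splitting basis, taken modulo $\mathbf Z$. By [CEGS, §3.5], the lattice is a point of some $\mathcal C^\tau$ exactly when, for each $i$:

- the norms $\nu_i$ and $\Phi\nu_{i-1}$ have the same values modulo $\mathbf Z$;
- their relative position $(a,b)$ satisfies $a,b\ge0$ and $a+b=e$.

The equations $a+b=e$ determine the $\nu_i$ from their classes $x_i$. We may therefore identify these Breuil–Kisin modules with the points $x\in\Omega$ such that, for each $i$,
$$\Phi x_{i-1}=g_ix_i\quad\text{for some } g_i\in\mathrm{GL}(M_i)\text{ with }\operatorname{val}\det g_i\equiv e \pmod 2.\tag{2.2.1}$$
The type depends only on the $\mathrm{SL}(M_i)$-orbits of the $x_i$. It is scalar if and only if the $x_i$ are vertices.

Divide each edge into $p$ *short edges* of length $1/p$, so that $\Phi$ maps short edges onto edges. A *cube* is a product $\xi=\prod\xi_i$ of closed short edges. We write $E_i$ for the edge containing $\xi_i$.

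We say that $\xi$ *rests on* its corner $\omega=(\omega_i)$ if each $E_i$ lies in the closed ball of radius $e$ about $\Phi\omega_{i-1}$. We call $\xi$ *admissible* if it rests on some corner.

**Lemma 2.2.2.** *Every $x\in\Omega$ lies in an admissible cube. Every admissible cube $\xi$ contains exactly one Breuil–Kisin module $\mathfrak M(\xi)$.*

*Proof.* Choose $\xi\ni x$ so that $\xi_i$ points towards $\Phi x_{i-1}$ whenever $x_i$ is a vertex different from $\Phi x_{i-1}$. Then some interior point of $E_i$ is within distance $e$ of $\Phi\xi_{i-1}$. So $E_i$ lies in the ball of radius $e$ about one end of $\Phi\xi_{i-1}$, and $\xi$ is admissible.

Now let $\xi$ be any admissible cube. Let $\theta_i:E_i\to\Phi\xi_{i-1}$ be the isometry which moves each end by a distance congruent to $e$ modulo $2$. These distances are at most $e+1$, hence at most $e$. By convexity $\theta_i$ moves every point by at most $e$.

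For $x\in\xi$, condition (2.2.1) says that $\theta_ix_i=\Phi x_{i-1}$ for all $i$. This system has a unique solution because the maps $\Phi^{-1}\theta_i$ are contractions, and the solution lies in $\Omega$. ∎

Suppose that $M$ is the $\varphi$-module of $\bar\rho$. Then $\mathfrak M(\xi)$ is a closed point of some $Y^\tau$. By (C1) it determines an irreducible component of $\operatorname{Spec}R^\tau$. Let $m(\xi)$ be the value of $m$ on the branches of that component.

By (C1) and Lemma 2.2.2, every component arises in this way. So we must show that $m(\xi)$ is independent of $\xi$.

### 2.3. Two elementary moves

**Lemma 2.3.1.** *Suppose that $\xi,\xi'$ rest on $\omega$ and differ only at an index $i$ for which $\omega_i$ is a vertex. Then $m(\xi)=m(\xi')$.*

*Proof.* Two edges at $\omega_i$ lie in the ball about $\Phi\omega_{i-1}$, so all of them do. Letting $\xi_i$ vary gives a family of Breuil–Kisin modules of constant type, parametrised by $\mathbf P^1$. This family lies in one connected component of $Y^\tau$. ∎

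Call $\omega$ *bad at $i$* if $\omega_i$ is a vertex and $d(\omega_i,\Phi\omega_{i-1})\equiv e-1\pmod 2$. Call it *good* if it is bad at no index.

Let $\tau=\eta\oplus\eta'$ be non-scalar. A geometric point of $\mathcal C^\tau$ then lies in a unique cube. The ends of $E_i$ are the classes of the $\eta$- and $\eta'$-isotypic parts of the lattice. There are $2^f$ ways $J$ of choosing one end $z_i$ for each $i$; these are the shapes of [CEGS, §4.5]. Each $J$ determines a corner, by $\Phi\omega_{i-1}=\theta_iz_i$. Let $\mathcal C_J\subset\mathcal C^\tau$ be the locus where the cube rests on this corner.

**Lemma 2.3.2.** *Each $\mathcal C_J$ is an irreducible component of $\mathcal C^\tau$. Whether its corner is good depends only on $J$, and if it is good then $\mathcal C_J$ is not contracted.*

*Proof.* By [CEGS, §§3.4, 3.7, 3.8], there is a smooth morphism from $\mathcal C^\tau$ to the special fibre of the Iwahori local model stack. It records the relative positions of $E_i$ and $\Phi\xi_{i-1}$.

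That special fibre is a product of $f$ factors, each with two irreducible components. They are indexed by the ends $y$ of $E_i$, and are given by requiring $\Phi\xi_{i-1}$ to lie in the ball of radius $e$ about $y$. Take $y$ to be the end other than $z_i$. The requirement then says that $d(y,\theta_iz_i)\le e-1$, or equivalently that $E_i$ lies in the ball of radius $e$ about $\theta_iz_i$.

Thus each $\mathcal C_J$ is a union of components, and distinct $J$ share none. Starting from norms of type $\tau$, we can choose $\varphi$ so that $\Phi\xi_{i-1}=E_i$ for all $i$. The resulting point lies on every $\mathcal C_J$. By (C3), each $\mathcal C_J$ is therefore a single component.

Write $i\in J$ if $z_i$ is the $\eta$-end; in the cuspidal case we index by $\mathbf Z/2f$, as in [CEGS]. Let $a_i\in(0,1)$ be the distance from $x_i$ to the $\eta$-end. Then $pa_{i-1}=\gamma_i+a_i$, where the $\gamma_i\in[0,p-1]$ are the digits of $(\eta/\eta')^{\pm1}$.

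The corner is bad at $i-1$ exactly when $d(\Phi z_{i-1},\theta_iz_i)=p$. This happens in the two cases
$$i-1\in J,\ \ i\notin J,\ \ \gamma_i=p-1,\qquad\text{and}\qquad i-1\notin J,\ \ i\in J,\ \ \gamma_i=0.$$
These are precisely the cases excluded in the parametrisation of $\mathrm{JH}(\tau)$ in [CEGS, App. B]. So there are $\#\mathrm{JH}(\tau)$ good $J$.

If the corner is bad at $i$, then $\xi_i$ can be rotated freely about $\omega_i$, so $\mathcal C_J$ is contracted. By (C3), the good $J$ give exactly the components which are not contracted. ∎

**Lemma 2.3.3.** *Suppose that $\xi,\xi'$ rest on a good corner $\omega$ and differ only at an index $i$ for which $\omega_i$ is not a vertex. Then $m(\xi)=m(\xi')$.*

*Proof.* Let $\tau,\tau'$ be the two types. Since $p>2$, one of $\xi_i,\xi_i'$ contains no vertex, so we may assume that $\tau$ is non-scalar. Let $J$ correspond to $\omega$.

Let $Y$ be a reduced irreducible component of the pull-back of $\mathcal C_J$ to $Y^\tau$ which passes through $\mathfrak M(\xi)$. By Lemma 2.3.2, the generic point of $Y$ maps to a branch $b$.

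Over $Y$ we have a lattice chain for each index, giving the edges $E_j$. Keep these chains, and replace the values of the norms by those of $\mathfrak M(\xi')$. At each geometric point of $Y$, this replaces the cube by its neighbour across the $i$th coordinate of the corner. The neighbour rests on the same corner, so it is admissible.

As $Y$ is reduced, we obtain a morphism $Y\to Y^{\tau'}$ taking $\mathfrak M(\xi)$ to $\mathfrak M(\xi')$. It preserves the $\varphi$-module, and so it lies over $\operatorname{Spec}R$ by [CEGS, §2.3]. Both components therefore contain $b$. ∎

### 2.4. Connectedness

**Proposition 2.4.1.** *If $\xi,\xi'$ rest on the same corner $\omega$, then $m(\xi)=m(\xi')$.*

*Proof.* By Lemma 2.3.1, we may assume that the cubes differ only at an index $i_0$ where $\omega_{i_0}$ is not a vertex. We make $\omega$ good by treating $i=i_0+1,\dots,i_0+f-1$ in turn.

Suppose that $\omega$ is bad at $i$. Then every direction at $\omega_i$ is allowed. By Lemma 2.3.1 we may rotate $\xi_i=\xi'_i$ so that $\Phi\xi_i$ points from $\Phi\omega_i$ towards the midpoint of $E_{i+1}$. Now replace $\omega_i$ by the other end of $\xi_i$.

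Both cubes rest on the new corner. It is not bad at $i$, and the only other index at which badness can have changed is $i+1$. No corner in the process is bad at $i_0$, so the final corner is good. Apply Lemma 2.3.3. ∎

**Proposition 2.4.2.** *For $x\in\Omega$, all admissible cubes containing $x$ have the same value of $m$.*

*Proof.* Let $\xi$ be such a cube. Call $i$ *outward* if $x_i$ is a vertex, $d(x_i,\Phi x_{i-1})=e$, and $E_i$ points away from $\Phi x_{i-1}$.

Define a point $\omega(x)$ as follows. If $x_j$ is an end of a short edge, put $\omega(x)_j=x_j$. Otherwise, choose an end of the short edge through $x_j$ whose image under $\Phi$ is nearest to $x_{j+1}$. Every admissible cube containing $x$ with no outward index rests on $\omega(x)$. By Proposition 2.4.1 these cubes have a common value of $m$. The cube constructed in Lemma 2.2.2 is one of them.

If every index is outward, then $x$ satisfies (2.2.1). Hence $\mathfrak M(\xi')=x$ for every admissible $\xi'\ni x$, and we are done.

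In the remaining case, choose an outward index $i$ such that $i+1$ is not outward. Then $\xi$ rests on a corner $\omega$ with $\omega_i=x_i$, and necessarily $d(x_i,\Phi\omega_{i-1})=e-1$. By Lemma 2.3.1 we may turn $\xi_i$ towards $\Phi x_{i-1}$ without changing $m(\xi)$. This lowers the number of outward indices, and we conclude by induction. ∎

*Proof of Theorem 2.1.1.* Lemma 2.2.2 and Proposition 2.4.2 define a function $m$ on $\Omega$. Let $x(t)$ be a geodesic in $\Omega$. For $t$ close to $t_0$, every cube containing $x(t)$ also contains $x(t_0)$. So $m$ is locally constant along geodesics. Since $\Omega$ is convex and meets every admissible cube, $m$ is constant. ∎

## 3. Global data

From now on $F$, $p$ and $\bar r$ are as in Theorem 1.1.1. For a representation $\rho$ we write $\rho^\dagger=\rho^{c,\vee}\otimes\varepsilon^{-3}$. For $v|p$, fix a uniformiser $\varpi_v$ and a lift $\phi_v\in G_{F_v}$ of $\mathrm{Art}(\varpi_v)$.

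### 3.1. A cyclic extension

Let $H$ be the projective image of $\bar r|_{G_{F(\zeta_p)}}$. By Dickson's classification, either $H$ has order prime to $p$, or it lies between $\mathrm{PSL}_2(\mathbf F_{p^n})$ and $\mathrm{PGL}_2(\mathbf F_{p^n})$ for some $n$. No normal subgroup of $H$ has a quotient of order $p$, and $H^1(H,\mathrm{ad}^0\bar r)=0$ [DDT, Lem. 2.48].

**Lemma 3.1.1.** *For each simple $H$-submodule $U\subset\mathrm{ad}\,\bar r$, there is $g\in G_{F(\zeta_p)}$ such that $U^g\neq0$ and both $\bar r(g)$ and $\bar r^c(g)$ are regular semisimple.*

*Proof.* Suppose that $p$ divides $\#H$. Then $U$ is $\mathrm{ad}^0\bar r$ or the scalars, so $U^g\ne0$ for all $g$. Exactly $p^{2n}$ elements of $H$ fail to be regular semisimple, and this is less than half of $H$. So some $g$ works for both $\bar r$ and $\bar r^c$.

Otherwise every non-trivial element of $H$ is regular semisimple. Some non-trivial element has invariants on $U$, because $\bar r(G_{F(\zeta_p)})$ spans the matrix algebra. Its preimage is a non-trivial coset of the projective kernel of $\bar r$. This coset cannot lie in the projective kernel of $\bar r^c$, since the two kernels have the same index. ∎

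Fix a level at which every element of $W(\bar r)$ occurs. By the lemma, there is a prime $\ell\equiv1\pmod p$, split in $F$ and prime to this level, such that $\bar r(\mathrm{Frob}_w)$ is regular semisimple for both $w|\ell$.

Twisting by a Dirichlet character of conductor prime to $p\ell$ changes neither side of Theorem 1.1.1. Choosing one whose values at $p$ and $\ell$ have large order, we may assume:

- **(3.1.2)** For $w|\ell$, the four eigenvalues of $(\bar r\oplus\bar r^\dagger)(\mathrm{Frob}_w)$ are distinct.
- **(3.1.3)** For $v|p$, the matrices $\bar r(\phi_v)$ and $\bar r^\dagger(\phi_v)$ have no common eigenvalue, and have different determinants.

Choose a prime $\ell_0$, unramified for $F$ and $\bar r$, which splits completely in $\mathbf Q(\zeta_p,p^{1/p},\ell^{1/p})$ but not in $\mathbf Q(\zeta_{p^2})$. Let $L\subset\mathbf Q(\zeta_{\ell_0})$ be the subfield of degree $p$. Both $p$ and $\ell$ split completely in $L$. Put $F'=FL$ and $\Gamma=\mathrm{Gal}(F'/F)$.

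Let $S$ consist of all places above a finite set of primes. We take this set to exclude $\ell$, and to contain $p$, $\ell_0$ and every prime at which $F$, $\bar r$ or the level is ramified.

### 3.2. Taylor–Wiles primes

Let $R^{\mathrm{loc}}$ be the completed tensor product of the framed deformation rings of $\bar r$ at the places in $S$.

**Lemma 3.2.1.** *There is an integer $q$, and for each $N$ a set $Q_N$ of $q$ places of $F$ prime to $S$ and $\ell$, with the following properties.*

1. *The set $Q_N$ is stable under conjugation. Its residue characteristics are $1$ modulo $p^N$ and split completely in $F'$.*
2. *For $w\in Q_N$, the matrix $\bar r(\mathrm{Frob}_w)$ is regular semisimple.*
3. *Let $R_N$ be the universal deformation ring of $\bar r$ on $G_{F,S\cup Q_N}$. The ring $R_N[[z_1,\dots,z_{4\#S-1}]]$ of deformations framed at $S$ is a quotient of $R^{\mathrm{loc}}[[x_1,\dots,x_{2q-4}]]$.*

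*Proof.* By the Greenberg–Wiles formula, (3) holds once $H^1(G_{F,S},\mathrm{ad}\,\bar r(1))$ injects into the local cohomology at $Q_N$. So it suffices to detect a given class $\kappa\ne0$ at infinitely many primes satisfying (1) and (2).

Let $F_N$ be the extension of $F'(\zeta_{p^N})$ cut out by $\mathrm{ad}\,\bar r$ and $\mathrm{ad}\,\bar r^c$. Then $\mathrm{Gal}(F_N/F(\zeta_p))=H'\times C$. Here $C$ is an abelian $p$-group with trivial action of $G_F$, and $H'$ is an extension of $H$ by a normal subgroup of $H$. The properties of $H$ above give $H^1(\mathrm{Gal}(F_N/F),\mathrm{ad}\,\bar r(1))=0$.

So the span of $\kappa(G_{F_N})$ contains a simple submodule $U$. Take $g$ as in Lemma 3.1.1, with trivial image in $C$. After multiplying $g$ by an element of $G_{F_N}$, we have $\kappa(g)\notin(g-1)\,\mathrm{ad}\,\bar r$. Now apply the Chebotarev density theorem. ∎

Let $R'_N$ be the universal deformation ring of $\bar r$ on $G_{F',S\cup Q_N}$. For a ring $B'$ with an action of $\Gamma$, let $B'_\Gamma$ be its largest quotient ring with trivial action.

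**Lemma 3.2.2.** *The deformation over $(R'_N)_\Gamma$ extends to $G_F$, and so defines a surjection $R_N\to(R'_N)_\Gamma$.*

*Proof.* Call this deformation $\rho$. Lift a generator of $\Gamma$ to an element $\gamma$ of an inertia group above $\ell_0$. There is a unique matrix $A$, residually trivial and of determinant $1$, with $A\rho(g)A^{-1}=\rho(\gamma g\gamma^{-1})$. Then $A^p\rho(\gamma^p)^{-1}$ is a residually trivial scalar.

The character $\det\rho$ kills the commutator subgroup of $G_F$. The inertia groups above $\ell_0$ in $G_F^{\mathrm{ab}}$ have $p$-part of order at most $p$, because $\ell_0\not\equiv 1 \pmod{p^2}$. Hence $\det\rho(\gamma^p)=1$, and the scalar is $1$. We may therefore set $\rho(\gamma)=A$. The resulting map is surjective because $R'_N$ is generated by traces. ∎

### 3.3. Coefficient systems

We use lattices $V=\otimes_{v|p}V_v$. Each $V_v$ comes with a quotient $R(V_v)$ of the framed deformation ring at $v$, in one of three ways:

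- $V_v$ is a lattice in $\sigma(\tau)^\vee$, and $R(V_v)=R^\tau$;
- $V_v=V_\sigma$, and $R(V_v)=R^\sigma$;
- *the ordinary case:* $V_v=V_{\mathrm{St}}$ for the untwisted Steinberg weight, and $R(V_v)$ is the ring $R^{\mathrm{ord}}$ defined below.

Let $\lambda$ be the highest weight of the algebraic part of $V_v$. Let $Z_v$ be the Hecke operator of the central element $\varpi_v$, made to act trivially on $V_v$.

In the ordinary case, let $T_v$ be the Hecke operator of $\mathrm{diag}(\varpi_v,1)$, divided by $\prod_\iota\iota(\varpi_v)^{\lambda_{\iota,2}}$, and put $u_v=T_v^2Z_v^{-1}$. In this case we always localise cohomology at $u_v-1$.

The ring $R^{\mathrm{ord}}$ parametrises lifts conjugate to $\left(\begin{smallmatrix}\psi_1&*\\0&\psi_2\end{smallmatrix}\right)$, subject to two conditions. On inertia, $\psi_1$ and $\psi_2$ agree with the crystalline characters of Hodge–Tate weights $\lambda_{\iota,2}$ and $\lambda_{\iota,1}+1$ respectively. The character $\psi=\psi_1(\psi_2\varepsilon)^{-1}$ is residually trivial. The invariant line is unique, since $\bar\varepsilon^2\neq1$ on $G_{F_v}$. Put
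$$u=\psi(\phi_v)\big(1+c\,\psi(\phi_v)^{-1}\big)^2\in R^{\mathrm{ord}},\qquad c=q_v\prod_\iota\iota(\varpi_v)^{\lambda_{\iota,1}-\lambda_{\iota,2}} .$$

**Lemma 3.3.1.** *If $R^{\mathrm{ord}}\ne0$, it is an $\mathcal O$-flat domain of dimension $5+[F_v:\mathbf Q_p]$. If moreover $\bar r|_{G_{F_v}}$ is not très ramifiée, then $u-1$ is not nilpotent in $R^{\mathrm{ord}}/\varpi$.*

*Proof.* The pairs $(\psi_1,\psi_2)$ are parametrised by $\mathcal O[[s,t]]$, where $t=\psi(\phi_v)-1$. The cohomology of $\psi\varepsilon$ is computed, compatibly with base change, by a complex of free modules in degrees $1,2$. Their ranks are $n=[F_v:\mathbf Q_p]+1$ and $1$. By local duality, $H^2=\mathcal O[[s,t]]/(t,\varpi^a)$ for some $a\ge1$.

Hence $R^{\mathrm{ord}}$ is formally smooth, of relative dimension $2$, over a completed local ring of
$$\mathcal O[[s,t]][c_1,\dots,c_n]/(tc_1+\varpi^ac_2).$$
This ring is flat, with regular generic fibre and reduced special fibre. It is therefore normal, which proves the first claim.

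A peu ramifiée class has trivial cup product with unramified classes. So it deforms over $\mathbf F[t]/t^2$, which means that $c_1$ vanishes at the closed point. Then $c_1=\varpi=0$ defines a component of the special fibre, and on it $u-1=t$ is nonzero. ∎

## 4. Local-global compatibility over $F'$

### 4.1. Statement of the result

Let $Q$ be the set of places of $F'$ above some $Q_N$. Let $K\subset\mathrm{GL}_2(\mathbf A_{F'}^\infty)$ be a neat level which is maximal at $p$ and outside $S\cup Q$. At $Q$ we assume that it lies between the Iwahori subgroup and its pro-unipotent radical. A *diamond operator* is given by an element of $p$-power order of $k_w^\times$, for $w\in Q$, placed in one diagonal entry.

Let $\mathbf T$ be the algebra generated by the spherical and diamond operators on
$$H^*(X_K,V^{\otimes p}/\varpi^m)_{\bar r}.$$
In the ordinary case we also include the $u_w$ for $w|v$.

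**Theorem 4.1.1.** *There is an integer $\delta$ depending only on $p$, an ideal $J\subset\mathbf T$ with $J^\delta=0$, and a lift $\rho:G_{F',S\cup Q}\to\mathrm{GL}_2(\mathbf T/J)$ of $\bar r$ matching the Hecke polynomials, such that:*

1. *for each $w|v|p$, the restriction $\rho|_{G_{F'_w}}$ defines a map $R(V_v)\to\mathbf T/J$, which takes $u$ to $u_w$ in the ordinary case;*
2. *each diamond operator is a root of the characteristic polynomial of $(\rho\oplus\rho^\dagger)(g)$, for some $g$.*

The existence of $\rho$ is [Sch, Cor. 5.4.4]. To prove (1) and (2), we may work at one $p$-adic place $\bar v$ of $L$ at a time. Note that $F'\otimes_LL_{\bar v}=F\otimes\mathbf Q_p$.

The Hochschild–Serre spectral sequence has at most $4p$ rows. So we may assume that the coefficients are $V/\varpi^m$, placed at $\bar v$ only. We may also assume that $K$ is pro-unipotent Iwahori at $Q$, and a deep principal congruence subgroup at the other places of $S$. We write $\mathcal H$ for the resulting localised cohomology.

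### 4.2. The Siegel boundary

Let $\widetilde G=\mathrm U(2,2)$ be the quasi-split unitary group of $F'/L$. Its locally symmetric spaces have complex dimension $d=4p$. Let $P=MN$ be the upper triangular Siegel parabolic. We identify $\mathrm{GL}_2(F')$ with $M(L)$ by $g\mapsto\mathrm{diag}(g,{}^t\bar g^{-1})$. The modulus character is then $\delta_P=|\det|^2$.

Let $k$ be a large multiple of $(p-1)p^m$, and twist $V$ by $(\mathrm N_{F/\mathbf Q}\circ\det)^{-k}$. This does not change $V/\varpi^m$. Let $\lambda$ now denote the twisted highest weight, and fix an embedding $\iota$ of $F'$ above $\bar v$. Then
$$\tilde\lambda=(-\lambda_{\iota c,2},-\lambda_{\iota c,1},\lambda_{\iota,1},\lambda_{\iota,2})$$
is a dominant weight for $\widetilde G_{\bar v}$.

Tensor the representation of highest weight $\tilde\lambda$ with the smooth factor of $V[1/p]$. The result is graded by the cocharacter defining $P$, and its lowest piece is $V[1/p]$. Let $N_0=N(\mathbf Z_p)$, and take the lattice
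$$\widetilde V=\bigoplus_{j\ge0}(p^{-1}\operatorname{Lie}N_0)^j\,V.$$

Choose a neat level $\widetilde K$ whose intersection with $P$ is $K\ltimes(\widetilde K\cap N)$. We take it hyperspecial outside $S\cup Q$, and pro-unipotent Iwahori at $Q$. At $\bar v$ we take $\widetilde K_{\bar v}=\overline N_1K_{\bar v}N_0$. Here $\overline N_1$ is a congruence subgroup of the opposite unipotent group, small enough that $\widetilde K_{\bar v}$ acts on $\widetilde V$. Write $\widetilde X$ for the space of level $\widetilde K$.

The elements of $M$ defining $Z_v$ and $T_v$ contract $N_0$. With the same rescaling as on $V$, they preserve $\widetilde V$. So they define commuting Hecke operators on the cohomology of $\widetilde X$, which we give the same names.

Let $\widetilde{\mathbf T}$ be generated by these operators, the diamond operators, and the spherical operators at good places split in $F'$. Map it to the Hecke algebra of $\mathrm{GL}_2$, using on the spherical part the Satake transform corresponding to $\rho\mapsto\rho\oplus\rho^\dagger$.

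The operator $Z_v$ has the single eigenvalue $(\bar\varepsilon\det\bar r)(\phi_v)$ on $\mathcal H$. This follows by passing to a level which trivialises the coefficients and comparing central characters. So $\mathcal H$ is supported at one maximal ideal $\widetilde{\mathfrak m}$ of $\widetilde{\mathbf T}$. *In the rest of this section, all cohomology for $\widetilde G$ is localised at $\widetilde{\mathfrak m}$.*

The representation $\bar r\oplus\bar r^\dagger$ has length two and satisfies (3.1.2), and $L\ne\mathbf Q$. So the theorem of Caraiani–Scholze [CS, Thm. 1.1] applies. For coefficients in $\widetilde V$ or $\widetilde V/\varpi^m$, at this or any deeper $p$-level, it gives
$$H^i=0\quad(i<d),\qquad H^i_c=0\quad(i>d).\tag{4.2.1}$$
In particular, $H^d$ with coefficients in $\widetilde V$ is torsion free.

The cohomology of the Borel–Serre boundary $\partial\widetilde X$ is that of its Siegel stratum. Indeed, the Galois representations of the other strata have a one-dimensional constituent; see [NT, §4] and [ACC+, Thm. 2.4.2].

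**Lemma 4.2.2.** *The $\widetilde{\mathbf T}$-module $\mathcal H^i$ is a quotient of $H^{i+d}(\widetilde X,\widetilde V/\varpi^m)$.*

*Proof.* By (4.2.1), restriction to the boundary is surjective in degrees at least $d$. The space $X_P$ of level $\widetilde K\cap P$ is open and closed in the Siegel stratum. Restriction to it is equivariant, because all our double cosets have coset representatives in $P$.

The map $X_P\to X_K$ is a bundle of oriented $d$-dimensional tori, and it has a section. The projection $\widetilde V\to V$, followed by integration along the fibres, gives
$$H^{i+d}(X_P,\widetilde V/\varpi^m)\to H^i(X_K,V/\varpi^m).$$
This map is split by the inclusion $V\subset\widetilde V$ and push-forward along the section.

It takes the operator of a contracting element of $M$ to the corresponding operator for $\mathrm{GL}_2$. At good places, the top cohomology of the fibre contributes the character $\delta_P$. So an eigensystem $\pi$ for $\mathrm{GL}_2$ corresponds to the normalised induction of $\pi\otimes|\det|$. The parameter of this induction, twisted by $|\cdot|^{-3/2}$, is $\mathrm{rec}^T(\pi)\oplus\mathrm{rec}^T(\pi)^\dagger$, as required. ∎

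### 4.3. Congruences to interior cohomology

Let $\widetilde X_n\to\widetilde X$ be obtained by imposing full level $p^n$ at the $p$-adic places other than $\bar v$. Let $H^d_!$ denote the image of $H^d_c$ in $H^d$.

**Lemma 4.3.1.** *For $n$ large, the annihilator in $\widetilde{\mathbf T}$ of $H^d_!(\widetilde X_n,\widetilde V)$ kills $H^*(\widetilde X,\widetilde V/\varpi^m)$.*

*Proof.* We first claim that $\varinjlim_nH^i(\partial\widetilde X_n,\widetilde V/\varpi^m)=0$ for $i\ge d$. Above a fixed component of the Siegel stratum, the components at level $n$ are classifying spaces of an arithmetic group $\Theta_n\subset P(L)$. This group has a filtration with three pieces.

- The first is $\Theta_n\cap N(L)$. In the limit, its mod $p$ cohomology is that of $N_0\cong\mathbf Z_p^4$.
- The second is a group of central units which are $1$ modulo $p^n$ away from $\bar v$. Such units lie in $L$ and have norm $\pm1$, so they are $\pm1$ modulo $p^n$ at $\bar v$. Leopoldt's conjecture holds for the abelian field $L$ [Bru]. So in the limit this piece has no mod $p$ cohomology in positive degrees.
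- The third is a torsion-free arithmetic subgroup of $\mathrm{PGL}_2(F')$. It has cohomological dimension at most $3p$.

The limit therefore vanishes above degree $3p+4$. Since $3p+4<4p=d$, the claim follows.

By the claim and (4.2.1), $\varinjlim H^i(\widetilde X_n,\widetilde V/\varpi^m)$ vanishes for $i\ne d$. Write $\Pi$ for the limit in degree $d$. It is a quotient of $\varinjlim H^d_c(\widetilde X_n,\widetilde V/\varpi^m)$. Since $H^{d+1}_c(\widetilde X_n,\widetilde V)=0$, it is the union of the images $\Pi_n$ of the groups $H^d_!(\widetilde X_n,\widetilde V)$.

Let $\mathcal G$ be the Galois group of the tower. Then
$$H^{i+d}(\widetilde X,\widetilde V/\varpi^m)=H^i(\mathcal G,\Pi)=\varinjlim_n H^i(\mathcal G,\Pi_n).$$
The left side is finite, and zero for large $i$. So for a single $n$ it is a quotient of $H^i(\mathcal G,\Pi_n)$ for all $i$. ∎

Fix such an $n$, and let $\widetilde A$ be the image of $\widetilde{\mathbf T}$ in $\operatorname{End}H^d_!(\widetilde X_n,\widetilde V)$. It is a finite flat local $\mathcal O$-algebra. By Lemmas 4.2.2 and 4.3.1, it acts on $\mathcal H$.

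### 4.4. The points in characteristic zero

Each $x:\widetilde A\to\overline{\mathbf Q}_p$ comes from a discrete cohomological automorphic representation $\tilde\pi$ of $\widetilde G$. By (3.1.2), no two of its Satake parameters at a place above $\ell$ have ratio $\ell$. So its Arthur parameter is generic.

By [Mok] and [Car], the representation $\tilde\pi$ is tempered. It has a Galois representation $\tilde\rho_x:G_{F'}\to\mathrm{GL}_4(\overline{\mathbf Q}_p)$ which satisfies local-global compatibility at all finite places. At each embedding $\iota$ above $\bar v$, the two smallest Hodge–Tate weights of $\tilde\rho_x$ are $\lambda_{\iota,1}+1$ and $\lambda_{\iota,2}$.

**Lemma 4.4.1.** *The algebra $\widetilde A$ is reduced. Let $v|\bar v$, and let $\rho_{x,v}\subset\tilde\rho_x$ be the sum of the generalised eigenspaces of $\phi_v$ whose eigenvalues lift those of $\bar r(\phi_v)$. Then $\rho_{x,v}$ is stable under $G_{F'_v}$, and $\rho_{x,v}\otimes\varepsilon^{-k}$ satisfies the conditions defining $R(V_v)$. In the ordinary case, $u$ takes the value $x(u_v)$ on it.*

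*Proof.* The operators $Z_v$ are units in $\widetilde A$. By the theory of the Jacquet module [BK, §§6–7], their eigenvalues arise from an irreducible representation $\pi=\otimes_{v|\bar v}\pi_v$ of $M$ such that $\pi\otimes|\det|$ is a constituent of the normalised Jacquet module of $\tilde\pi_{\bar v}$. The same holds for $T_v$. Each $\pi_v$ contains the dual of the smooth factor of $V_v$.

Semisimplified parameters are compatible with parabolic induction ([Moe]; see also [Pen, Prop. 2.4.3]). So the semisimplification of $\mathrm{rec}^T(\pi_v)$ is a summand of that of $\mathrm{WD}(\tilde\rho_x|_{G_{F'_v}})$.

That $x(Z_v)$ is a unit says exactly that the two slopes of $\mathrm{rec}^T(\pi_v)$ add up to the sum of the two smallest Hodge slopes. By weak admissibility, the Newton and Hodge polygons therefore meet at abscissa $2$.

For $k$ large, the Hodge slopes jump by more than one at this point, and hence so do the Newton slopes. Thus the Weil–Deligne representation is a direct sum $W_1\oplus W_2$, where $W_1$ carries the two smallest slopes. The summand $W_1$ is weakly admissible, with the two smallest Hodge–Tate weights at each embedding. It defines a subrepresentation $\rho_1\subset\tilde\rho_x|_{G_{F'_v}}$ of weight $\lambda$.

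The tempered parameter of $\tilde\pi_{\bar v}$ now factors through $M$. So $\tilde\pi_{\bar v}$ is a summand of the induction of $\pi'\otimes|\det|$, where $\mathrm{rec}^T(\pi'_v)$ is the Frobenius semisimplification of $W_1$. By the geometric lemma, every other constituent of the Jacquet module of this induction involves a slope of $W_2$. Hence $\pi=\pi'$.

It follows that $\rho_1$ is potentially crystalline of the required type. It also follows that $Z_v$ and $T_v$ act by scalars on the contribution of $\tilde\pi$. The other generators act semisimply, so $\widetilde A$ is reduced.

We have $(\varepsilon\det\rho_1)(\phi_v)=x(Z_v)$, so $\det\rho_1(\phi_v)$ lifts $\det\bar r(\phi_v)$. By (3.1.3), this forces $\rho_1=\rho_{x,v}$.

In the ordinary case $x(T_v)$ is a unit. So $\rho_1$ is ordinary, and $\psi_1(\phi_v)$ is the unit root of $X^2-x(T_v)X+c\,x(Z_v)$. This gives $u=x(u_v)$. ∎

### 4.5. Proof of Theorem 4.1.1

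The following argument is adapted from [CN, Prop. 3.2.4]. We may adjoin the $Z_v$ and $T_v$ to $\mathbf T$, and so obtain a map $\widetilde A\to\mathbf T/J$. If $T_v$ has two residual eigenvalues, we carry out this whole section for each of them separately.

Let $\mathcal E$ be the image of $\widetilde A[G_{F'}]$ in $\prod_xM_4(\overline{\mathbf Q}_p)$. It is finite over $\widetilde A$, and by the Chebotarev density theorem its traces lie in $\widetilde A$.

The representations $\bar r$ and $\bar r^\dagger$ of $G_{F'}$ are irreducible and distinct. So the image of $\rho\oplus\rho^\dagger$ spans $M_2(\mathbf T/J)^2$. Comparing traces shows that $\rho\oplus\rho^\dagger$ factors through $\mathcal E$.

By (3.1.3) and Hensel's lemma, there is an idempotent $\mathbf e\in\widetilde A[\phi_v]\subset\mathcal E$ which projects onto each $\rho_{x,v}$. It maps to $(1,0)\in M_2(\mathbf T/J)^2$.

Lift the matrix units along $\mathbf e\mathcal E\mathbf e\twoheadrightarrow M_2(\mathbf F)$. Each diagonal unit has trace congruent to $1$, hence rank one at every $x$. It follows that $\mathbf e\mathcal E\mathbf e\cong M_2(\widetilde A)$.

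By Lemma 4.4.1, the map $g\mapsto\varepsilon^{-k}(g)\,\mathbf eg\mathbf e$ is a representation $G_{F'_v}\to\mathrm{GL}_2(\widetilde A)$. Since $\varepsilon^k\equiv1\pmod{\varpi^m}$, it lifts a conjugate of $\rho|_{G_{F'_v}}$. As $\widetilde A$ is reduced and flat, it defines a map $R(V_v)\to\widetilde A$. This proves (1).

At $w\in Q$, the representation $\tilde\pi_w$ has vectors fixed by the pro-unipotent Iwahori subgroup. By local-global compatibility, the diamond operator of $a\in k_w^\times$ acts by an eigenvalue of $\tilde\rho_x(g)$, where $g$ lifts $\mathrm{Art}(a)$. The resulting polynomial identity holds in $\widetilde A$, and gives (2). ∎

## 5. Descent to $F$

### 5.1. Herbrand cycles

Let $B'$ be a complete Noetherian local $\mathcal O$-algebra with residue field $\mathbf F$ and an action of $\Gamma=\langle\gamma\rangle$. Put $B=B'_\Gamma$. The norm $b\mapsto\prod_j\gamma^jb$ is additive modulo traces, so it defines a ring homomorphism
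$$\mathrm{Nm}:B/p\to\widehat H^0(\Gamma,B').$$
Its image contains all $p$th powers, so it is finite. Thus, if $M$ is a finite $B'$-module with a semilinear action of $\Gamma$, its Tate cohomology groups are finite $B/p$-modules.

Assume that $\dim B/p\le D$, and put
$$h(M)=[\widehat H^0(\Gamma,M)]_D-[\widehat H^1(\Gamma,M)]_D .$$

**Lemma 5.1.1.** *The cycle $h(M)$ is a rational linear combination of special fibres of $\mathcal O$-flat integral closed subschemes of $\operatorname{Spec}B$ of dimension $D+1$.*

*Proof.* The function $h$ is additive in exact sequences and vanishes on induced modules. We use induction on the dimension of the support of $M$. By dévissage, we may assume that $B'$ is reduced and that $\Gamma$ permutes its minimal primes transitively.

Suppose that $\Gamma$ acts non-trivially on $B'$. Then the total ring of fractions is a Galois algebra over its invariants. By Galois descent, $M^{\oplus p}$ and the induced module $M\otimes\mathbf Z[\Gamma]$ are generically isomorphic. So there is an equivariant map between them whose kernel and cokernel have smaller support, and the inductive hypothesis applies.

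Suppose that $\Gamma$ acts trivially on $B'$. Put
$$\chi(M)=[M/p]_D-[M[p]]_D=\sum_{\mathfrak q}\operatorname{length}(M_{\mathfrak q})\,[B/(\mathfrak q,p)]_D ,$$
where $\mathfrak q$ runs over the primes of dimension $D+1$ which do not contain $p$. Here $\mathrm{Nm}$ is the Frobenius map, which multiplies $D$-cycles by $p^D$.

If $\Gamma$ acts trivially on $M$, then $h(M)=p^D\chi(M)$. If the trace kills $M$, then $(\gamma-1)^{p-1}$ acts as $p$ times a unit, and $h(M)=-p^D\chi(M)/(p-1)$. Apply these two formulae to $M^\Gamma$ and $M/M^\Gamma$. ∎

### 5.2. Smith theory

Fix a neat $\Gamma$-stable level $K'$ over $F'$. We take it maximal at $p$ and outside $S$, and a deep principal congruence subgroup at the other places of $S$. Put $K=(K')^\Gamma$. We may assume that every element of $W(\bar r)$ occurs at level $K$. Let $X_N$ and $X'_N$ be the spaces obtained from $K$ and $K'$ by adding Iwahori level at $Q_N$.

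**Lemma 5.2.1.** *We have $(X'_N)^\Gamma=X_N$.*

*Proof.* Write $K'_N$ for the level of $X'_N$. The group $\mathrm{GL}_2(F')$ acts freely on the product of the symmetric space with $\mathrm{GL}_2(\mathbf A_{F'}^\infty)/K'_N$. By Hilbert's Theorem 90, a fixed point of $X'_N$ lifts to a fixed point of this product, uniquely up to $\mathrm{GL}_2(F)$.

The fixed locus in the symmetric space is the symmetric space over $F$. It remains to see that $H^1(\Gamma,K'_N)$ is trivial. This follows from Shapiro's lemma at the split places, and from Lang's theorem at the inert places outside $S$. At the remaining places the level has pro-order prime to $p$. ∎

Let $\mathbf T_N$ be the abstract Hecke algebra over $F$ generated by the spherical operators at the good places which split in $F'$, and by the usual $U$-operators at $Q_N$. In the ordinary case we also include $T_v$ and $Z_v^{\pm1}$. Then $\mathbf T_N^{\otimes p}$ acts on the cohomology of $X'_N$.

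Order the Frobenius eigenvalues at each place of $Q_N$. Together with $\bar r$, this determines localisations of the cohomology of $X_N$ and $X_N'$, which we suppress from the notation. No information is lost by using only split places, because $\bar r$ is the unique extension of $\bar r|_{G_{F'}}$ to $G_F$.

Let $\mathcal W$ be a finite $\Gamma$-equivariant local system on $X'_N$. The group $\Gamma$ acts freely off $X_N$, so restriction to $X_N$ is an isomorphism on Tate hypercohomology. We obtain two $2$-periodic spectral sequences with a common abutment:
$$\widehat H^i\big(\Gamma,H^j(X'_N,\mathcal W)\big)\ \Longrightarrow\ \mathbf H^{i+j}\ \Longleftarrow\ H^j\big(X_N,\widehat H^i(\Gamma,\mathcal W)\big).\tag{5.2.2}$$

As in [TV], these are $\mathbf T_N$-equivariant if $t$ acts on the left by its norm $t^{\otimes p}$. To see this, let $t$ be a double coset, and restrict the correspondence $t^{\otimes p}$ over $X_N$. It is the disjoint union of the correspondence $t$ and a space on which $\Gamma$ acts freely. The latter has no Tate hypercohomology.

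### 5.3. Patching

We patch by ultraproducts, following [Sch2, §9]. Put $\Delta=\mathbf Z_p^{2q}$ and $\Lambda=\mathcal O[[\Delta]]$. The Iwahori subgroup at $Q_N$ surjects onto $\Delta/p^N$. So a finite module $\mathcal W$ for $\mathrm{GL}_2(\mathcal O_F\otimes\mathbf Z_p)\times\Delta$ gives a local system on $X_N$ for all large $N$.

When $\Delta$ acts trivially, the localised cohomology of $X_N$ equals that of $X_K$ [KT, Lem. 6.25]. By dévissage, the order of $H^i(X_N,\mathcal W)$ is bounded independently of $N$.

Let $H^i_\infty(\mathcal W)$ be the ultraproduct of these groups along a fixed non-principal ultrafilter. Extend it to profinite $\mathcal W$ by inverse limits. This is a $\delta$-functor. It vanishes unless $i\in\{1,2\}$, since $\bar r$ is irreducible and the $X_N$ are open $3$-manifolds. Define $H'^{\,i}_\infty$ in the same way over $F'$.

The embedding dimension of $R'_N$ is bounded. So we can choose spherical elements $t_{N,1},\dots,t_{N,n}$ in the maximal ideal of $\mathbf T_N$, with $n$ independent of $N$, whose $p$ copies generate $R'_N$. Put
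$$A=\mathcal O[[t_1,\dots,t_n]],\qquad A'=A^{\widehat\otimes p},$$
so that $A'_\Gamma=A$. In the ordinary case we add one variable for $u_v-1$. Then $A$ acts on $H^i_\infty$, and $A'$ acts on $H'^{\,i}_\infty$.

Let $R'_N(V)$ be the quotient of $R'_N$ given by the conditions $R(V_v)$ at all $p$-adic places. It is a quotient of $A'$ by a $\Gamma$-stable ideal $I_N$; the extra variables map to the elements $u-1$. Let $I$ be the ultralimit of the $I_N$. This is the ideal which agrees with almost all $I_N$ modulo any given power of the maximal ideal. Put $R_\infty(V)=(A'/I)_\Gamma$.

Let $R^{\mathrm{loc}}(V)$ be the quotient of $R^{\mathrm{loc}}$ given by the $R(V_v)$. The ultralimit of the maps in Lemmas 3.2.1 and 3.2.2 is a surjection
$$R^{\mathrm{loc}}(V)[[x_1,\dots,x_{2q-4}]]\twoheadrightarrow R_\infty(V)[[z_1,\dots,z_{4\#S-1}]].\tag{5.3.1}$$
We make these choices before imposing the conditions at $p$, so that they are compatible as $V$ varies.

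The framed deformation rings away from $p$ have special fibres of dimension $4$ [Sho, Thm. 2.5]. Hence
$$\dim R_\infty(V)/\varpi\le(4\#S+2)+(2q-4)-(4\#S-1)=2q-1.\tag{5.3.2}$$

Put $M(\mathcal W)=H^2_\infty(\mathcal W\otimes\Lambda)$ and $\overline V=V/\varpi$.

**Theorem 5.3.3.**

1. *The functor $M$ is exact on finite $\mathbf F$-representations of $\mathrm{GL}_2(\mathcal O_F\otimes\mathbf Z_p)$.*
2. *The $A$-module $M(\overline V)$ is finite and supported on $\operatorname{Spec}R_\infty(V)$. It is zero or has dimension $2q-1$.*
3. *The cycle $[M(\overline V)]_{2q-1}$ is a rational linear combination of special fibres of $\mathcal O$-flat integral closed subschemes of $\operatorname{Spec}R_\infty(V)$ of dimension $2q$.*
4. *We have $M(\sigma^\vee)\ne0$ if and only if $\sigma\in W(\bar r)$. In that case $H^1(X_K,\sigma^\vee)_{\bar r}\neq0$.*

*Proof.* Put $\mathcal W=V\otimes\Lambda$ and $M'^{\,j}=H'^{\,j}_\infty(\mathcal W^{\widehat\otimes p})$. By Nakayama's lemma, $M'^{\,j}$ is finite over $\Lambda^{\widehat\otimes p}$. By Theorem 4.1.1(1), it is killed by $I^\delta$. By Theorem 4.1.1(2), each standard generator of $\Delta^p$ acts on it as a root of a monic polynomial over $A'$. Hence $M'^{\,j}$ is finite over $A'/I^\delta$.

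The module $\mathcal W^{\widehat\otimes p}$ has a topological basis permuted by $\Gamma$. So its odd Tate cohomology vanishes. The map $w\mapsto w^{\otimes p}$ identifies its even Tate cohomology with
$$\mathcal W_1=\mathcal W\,\widehat\otimes_{\mathcal O,\mathrm{Frob}}\,\mathcal O/p .$$
This has a filtration whose graded pieces are $\operatorname{ord}_\varpi(p)$ copies of $\overline V\otimes\Lambda$. Under this identification, the norm action of $\mathbf T_N$ becomes its usual action, scalars included.

Now patch (5.2.2). The right-hand spectral sequence involves only $j=1,2$, so it degenerates. We obtain an $A$-linear spectral sequence
$$\widehat H^i(\Gamma,M'^{\,j})\Longrightarrow\begin{cases}H^2_\infty(\mathcal W_1)&i+j\text{ even},\\ H^1_\infty(\mathcal W_1)&i+j\text{ odd},\end{cases}\tag{5.3.4}$$
where $A$ acts on the left through $\mathrm{Nm}$.

The module $H^1_\infty(\overline V\otimes\Lambda)$ embeds in $H^1_\infty(\mathcal W_1)$, and $M(\overline V)$ is a quotient of $H^2_\infty(\mathcal W_1)$. So both are finite over $A$ and supported on $\operatorname{Spec}R_\infty(V)$. They are also finite over $\Lambda/\varpi$, which has dimension $2q$. By (5.3.2) they are torsion over $\Lambda/\varpi$.

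On the other hand, $H^1_\infty(\overline V\otimes\Lambda)$ is torsion free over $\Lambda/\varpi$, because $H^0_\infty$ vanishes identically. It is therefore zero. Taking $V=V_\sigma$ for every $\sigma$ gives (1).

Applying the functor to a free resolution of $\mathbf F$ now shows that
$$\operatorname{Tor}_i^{\Lambda/\varpi}(M(\overline V),\mathbf F)=H^{2-i}(X_K,\overline V)_{\bar r}.$$
So if $M(\overline V)$ is nonzero, it is a torsion module of projective dimension exactly one. It then has dimension $2q-1$. This proves (2) and (4).

Finally, taking Euler characteristics in (5.3.4) gives
$$\operatorname{ord}_\varpi(p)\,[M(\overline V)]_{2q-1}=\sum_j(-1)^jh(M'^{\,j}).$$
Part (3) follows from Lemma 5.1.1, applied to $A'/I^\delta$. ∎

## 6. The weight part of Serre's conjecture

If $\sigma\in W(\bar r)$, then $R_\infty(V_\sigma)\neq0$ by Theorem 5.3.3. So each $R^{\sigma_v}$ is nonzero, which means that $\sigma_v\in W(\bar r|_{G_{F_v}})$. This is one inclusion in Theorem 1.1.1.

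For the other inclusion, fix $v|p$ and put $\bar\rho=\bar r|_{G_{F_v}}$. If there is a second place above $p$, fix a weight $\sigma^v$ there. Let
$$W_v=\{\sigma:\ \sigma\otimes\sigma^v\in W(\bar r)\}\subset W(\bar\rho).$$
We will show that if $W_v$ is non-empty, then $W_v=W(\bar\rho)$. Since $W(\bar r)$ is non-empty, applying this at each place in turn proves the theorem.

If $\bar\rho$ is très ramifiée, then $W(\bar\rho)$ has one element and there is nothing to prove. We assume from now on that it is not.

### 6.1. Local cycles

Take the lattice $V_{\sigma^v}$ at the second place, if there is one. The source of (5.3.1) is then $R(V_v)\,\widehat\otimes\,C$, where $C$ does not depend on $V_v$. Choose a finite map $\mathcal O[[y_1,\dots,y_s]]\to C$ with $s=\dim C/\varpi$.

Adjoin the variables $z_i$ to the cycle of $M(\overline V)$, and push it forward along the resulting finite map to $\operatorname{Spec}R(V_v)[[y]]$. By the count in (5.3.2), we get a top-dimensional cycle on the special fibre. We may view it as a top-dimensional cycle $Z(V_v)$ on $\operatorname{Spec}R(V_v)/\varpi$.

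Theorem 5.3.3 gives the following properties.

- **(a)** The cycle $Z(V_\sigma)$ is effective, and it is nonzero exactly when $\sigma\in W_v$.
- **(b)** If $V_v$ is a lattice in $\sigma(\tau)^\vee$, then $Z(V_v)=\sum_{\sigma\in\mathrm{JH}(\tau)}Z(V_\sigma)$.
- **(c)** The cycle $Z(V_v)$ is a rational linear combination of special fibres of irreducible components of $\operatorname{Spec}R(V_v)$.

### 6.2. Non-Steinberg weights

**Proposition 6.2.1.** *If $W_v$ contains one non-Steinberg weight, then it contains every non-Steinberg weight in $W(\bar\rho)$.*

*Proof.* For $b\in B_\sigma$, let $m(b)$ be the multiplicity of $b$ in $Z(V_\sigma)$. By (b) and (C4), the cycle attached to a tame type $\tau$ is $\sum m(b)\,b$, the sum running over the minimal primes of $R^\tau/\varpi$.

By (C2), each such $b$ lies on exactly one component of $\operatorname{Spec}R^\tau$, and has multiplicity one in its special fibre. So (c) says that $m$ satisfies the hypothesis of Theorem 2.1.1. Thus $m$ is constant. By (a) the constant is positive, and (a) then gives the result. ∎

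### 6.3. Steinberg weights

**Proposition 6.3.1.** *For a character $\chi$ of $k_v^\times$, we have $\mathrm{St}\otimes(\chi\circ\det)\in W_v$ if and only if $\chi\circ\det\in W_v$.*

*Proof.* We may twist $\bar r$ by a global character before making the choices of Section 3. So we may assume that $\chi=1$. Let $\mathrm{Iw}$ be the Iwahori subgroup at $v$. Recall that $\operatorname{Ind}_{\mathrm{Iw}}^{\mathrm{GL}_2(\mathcal O_v)}\mathbf F=\mathbf 1\oplus\mathrm{St}$.

Suppose that $\mathrm{St}\in W_v$ and $\mathbf 1\notin W_v$. Take any finite coefficient system over $\mathbf F$ whose constituents are all $(\sigma^v)^\vee$. Its localised cohomology on $X_N$ vanishes. So its cohomology at level $\mathrm{Iw}$ equals its cohomology in weight $\mathrm{St}$.

On this space the generator of the finite Hecke algebra acts by $-1$. Hence $T_v$ acts, up to sign, as the element $\left(\begin{smallmatrix}0&1\\\varpi_v&0\end{smallmatrix}\right)$ normalising $\mathrm{Iw}$. It follows that $T_v^2=Z_v$. Thus $u_v=1$ on the nonzero module $M(\mathrm{St}\otimes(\sigma^v)^\vee)$.

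Now use the ordinary case of Section 3.3. We obtain a nonzero cycle on $\operatorname{Spec}R^{\mathrm{ord}}/\varpi$, supported on the locus $u=1$. Since $R^{\mathrm{ord}}$ is a domain, (c) shows that this cycle has full support. This contradicts Lemma 3.3.1.

The converse is Ihara's lemma, whose proof we recall. Suppose that $\mathbf 1\in W_v$ and $\mathrm{St}\notin W_v$. Let $\pi$ be the limit, over all levels at $v$, of the localised $H^1$ with coefficients in $(\sigma^v)^\vee$. The localised $H^0$ vanishes at every level. So $H^1$ in weight $\sigma$ is $\operatorname{Hom}_{\mathrm{GL}_2(\mathcal O_v)}(\sigma,\pi)$, and pull-back to any deeper level is injective on $H^1$.

By Theorem 5.3.3(4), we have $\pi^{\mathrm{Iw}}=\pi^{\mathrm{GL}_2(\mathcal O_v)}\neq0$. This space is stable under the normaliser of $\mathrm{Iw}$, so it is fixed by $\mathrm{SL}_2(F_v)$. After passing to a level which trivialises $\sigma^v$, we get a nonzero localised class in $H^1$, with trivial coefficients, which is fixed by $\mathrm{SL}_2(F_v)$.

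On each connected component, this class is a homomorphism from a congruence subgroup of $\mathrm{SL}_2(F)$ to $\mathbf F$. By the amalgam decomposition at $v$, it extends to the corresponding $\{v\}$-arithmetic group. The congruence kernel of that group has order dividing $\#\mu(F)$ [Ser], which is prime to $p$. So the class vanishes at some deeper level, which is a contradiction. ∎

*Proof of Theorem 1.1.1.* Suppose that $W_v$ is non-empty. By Proposition 6.3.1, it contains a non-Steinberg weight. By Proposition 6.2.1, it contains all the non-Steinberg weights of $W(\bar\rho)$.

Suppose that $\mathrm{St}\otimes(\chi\circ\det)\in W(\bar\rho)$. Since $\bar\rho$ is not très ramifiée, we have $\chi\circ\det\in W(\bar\rho)$, by the proof of [CEGS, Lem. B.5]. By Proposition 6.3.1, this Steinberg weight also lies in $W_v$. Hence $W_v=W(\bar\rho)$, as required. ∎
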